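\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=2.5cm]{geometry}

\title{Real index pairings under interactions:\\ every entry of the periodic table survives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{defini}[theo]{Definition}
\newtheorem{proposi}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\CM}{{\mathbb C}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\HM}{{\mathbb H}}
\newcommand{\KM}{{\mathbb K}}
\newcommand{\Aa}{{\cal A}}
\newcommand{\Bb}{{\cal B}}
\newcommand{\Dd}{{\cal D}}
\newcommand{\Ll}{{\cal L}}
\newcommand{\Mm}{{\cal M}}
\newcommand{\Pp}{{\cal P}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\dist}{{\rm dist}}

\begin{document}

\maketitle

\begin{abstract}
The strong index of a gapped system of free lattice fermions lies in $\ZM$ or $\ZM_2$, as listed in the periodic table. It is proved that, in each of the ten symmetry classes and in every dimension, this index is constant modulo $2$ along symmetric gapped deformations with short-range interactions of arbitrary strength. Hence all $16$ $\ZM_2$-valued pairings computed by the skew localizer separate interacting phases, and no integer entry collapses completely. For the integer entries finer congruences are obtained. The proof combines a pump for families of many-body states with Adams' results on the image of $J$. These show that Bott periodicity persists in the presence of interactions, modulo denominators of Bernoulli numbers.
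\end{abstract}

\section{Introduction}

The periodic table \cite{Kit,SRFL} assigns one of the groups $0$, $\ZM$ and $\ZM_2$ to each symmetry class and each dimension $d$. For disordered systems its entries are the values of index pairings \cite{GS}. Doll and Schulz-Baldes \cite{DS} expressed the $16$ $\ZM_2$-valued ones by the Pfaffian of a finite matrix, the skew localizer. All these indices are built from a one-particle Hamiltonian, so they give no information on deformations through interacting systems. Such deformations do change the table: eight Majorana chains become trivial \cite{FK}. Field theory predicts that the integer entries in odd dimension are reduced to cyclic groups of even order, and that all other entries are unaffected \cite{MFM,FH,DKS}.

\vspace{.2cm}

The proofs for lattice systems in the literature concern $d\leq 2$. Many-body indices for chains were constructed in \cite{BSB,BO,MS}. In $d=2$ there are the Hall conductance \cite{HM,BBDF,KS1}, the many-body Fu-Kane-Mele index \cite{BBR}, and Sopenko's index, which detects the Chern number of a superconductor modulo $48$ \cite{Sop}. The obstacle in higher dimension is that a deformation can pump invertible states of any lower dimension, and these are classified only up to dimension one.

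\vspace{.2cm}

This article treats all ten classes in all dimensions. It proves the predicted stability of every $\ZM_2$-entry and shows that the generator of every integer entry remains non-trivial. This includes the five chiral classes, in which interactions do cause a reduction. No classification of invertible states is used.

\vspace{.2cm}

Several ingredients come from earlier work. The pump goes back to Kitaev. Its rigorous treatment by connections follows Kapustin, Sopenko and Artymowicz \cite{KS2,AKS} and Kubota \cite{Kub2}, who built an $\Omega$-spectrum of invertible lattice states. The auxiliary lattice directions used below are also Kubota's device. Permutations of copies of a state are the basis of \cite{Sop}, the role of stable homotopy operations is discussed in \cite{GJF}, and dimensional reduction by gauge fields is familiar from \cite{QHZ}. The invariant of chains used below is that of \cite{FK,BO}.

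\subsection{Free insulators and their strong index}

Let $V$ be a Euclidean space of finite even dimension, describing the Majorana modes at one site. The observable algebra $\Aa$ is the unital $C^*$-algebra generated by self-adjoint elements $\gamma(f)$, real-linear in $f\in\ell^2(\ZM^d,V)$, with $\gamma(f)^2=\|f\|^2\one$. A symmetry class is given by an action of $\KM\in\{\RM,\CM,\HM\}$ on $V$, with the unit scalars acting isometrically, and possibly by an orthogonal map $t$ on $V$:
\begin{center}
\begin{tabular}{|c||c|c||c|c|c|c|c|c|c|c|}
\hline
class & A & AIII & AI & BDI & D & DIII & AII & CII & C & CI\\
\hline
$j$ & & & $0$ & $1$ & $2$ & $3$ & $4$ & $5$ & $6$ & $7$\\
$\KM$ & $\CM$ & $\CM$ & $\CM$ & $\RM$ & $\RM$ & $\RM$ & $\CM$ & $\HM$ & $\HM$ & $\HM$\\
$t^2$ & none & $\one$ & $\one$ & $\one$ & none & $-\one$ & $-\one$ & $\one$ & none & $-\one$\\
\hline
\end{tabular}
\end{center}
The map $t$ is conjugate-linear in AI and AII, and $\KM$-linear otherwise. The unit scalars act on $\Aa$ by automorphisms, namely fermion parity, charge rotations or spin rotations. Time reversal is the antilinear automorphism $T\gamma(f)=\gamma(tf)$. It acts on states by $(T\omega)(A)=\overline{\omega(T^{-1}A)}$.

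\vspace{.2cm}

An {\it insulator} is a $\KM$-linear operator $J=-J^*=-J^{-1}$ on $\ell^2(\ZM^d,V)$ which anticommutes with $t$ and whose matrix elements decay faster than any power of the distance, uniformly over the lattice. It is the phase of a gapped Hamiltonian in the Majorana representation. No periodicity is assumed. The ground state $\omega_J$ is the pure quasi-free state with
$$
\omega_J(\gamma(f)\gamma(g))\;=\;\langle f,g\rangle+\imath\,\langle f,Jg\rangle\;.
$$
The strong index $\Ind(J)$ of \cite{GS} lies in $KO_{j-d}=KO^{d-j}({\rm pt})$. This group is infinite cyclic for $j-d\equiv0,4$ and equal to $\ZM_2$ for $j-d\equiv 1,2$ modulo $8$, and it vanishes otherwise. In class A with $d$ even and in class AIII with $d$ odd the group is infinite cyclic. Each infinite cyclic group is identified with $\ZM$, so that the entries usually denoted by $2\,\ZM$ are counted in units of their generator.

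\subsection{Stability under interactions}

A {\it generator} is a collection $\Phi=(\Phi_z(s))$ of even skew-adjoint elements of $\Aa$, indexed by sites $z$ and times $s\in[0,1]$, with $\Phi_z(s)$ localized near $z$ up to rapidly decaying tails (see Section~\ref{sec-LGA}). It defines automorphisms by
$$
\partial_s\alpha^\Phi_s\;=\;\alpha^\Phi_s\circ\delta_{\Phi(s)}\;,\qquad \alpha^\Phi_0\;=\;{\rm id}\;,\qquad \delta_{\Phi(s)}(A)\;=\;\sum_z\,[\Phi_z(s),A]\;.
$$
It is {\it symmetric} if each $\Phi_z(s)$ is invariant under the unit scalars and under $T$.

\begin{defini}
\label{def-equiv}
Two insulators $J$ and $J'$ are equivalent under interactions if there are an insulator $J''$ of the same class and a symmetric generator $\Phi$ with $\omega_{J'\oplus J''}=\omega_{J\oplus J''}\circ\alpha_1^\Phi$.
\end{defini}

Let $m_r$ be the denominator of $\mathsf{B}_{2r}/4r$, where $\mathsf{B}_{2r}$ is the Bernoulli number. Thus $m_1=24$, $m_2=240$, $m_3=504$, and $24$ divides every $m_r$.

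\begin{theo}
\label{theo-main}
Let $d\geq1$ and let $J$ and $J'$ be insulators of any of the ten classes which are equivalent under interactions.
\begin{enumerate}[{\rm (i)}]
\item If the strong index is $\ZM_2$-valued, then $\Ind(J)=\Ind(J')$.
\item If it is integer-valued, then $\Ind(J)\equiv\Ind(J')$ modulo the even number listed below. An entry $\infty$ stands for equality, and $m=m_{(d+2)/4}$.
\end{enumerate}
\begin{center}
{\rm
\begin{tabular}{|c||c|c|c|c|c|c|c|c|}
\hline
$d$ mod $8$ & $0$ & $1$ & $2$ & $3$ & $4$ & $5$ & $6$ & $7$\\
\hline\hline
A & $\infty$ & & $\infty$ & & $\infty$ & & $\infty$ & \\
AIII & & $4$ & & $4$ & & $4$ & & $4$\\
\hline
AI & $\infty$ & & & & $\infty$ & & $\ZM_2$ & $\ZM_2$\\
BDI & $\ZM_2$ & $8$ & & & & $2$ & & $\ZM_2$\\
D & $\ZM_2$ & $\ZM_2$ & $m$ & & & & $m$ & \\
DIII & & $\ZM_2$ & $\ZM_2$ & $2$ & & & & $2$\\
AII & $\infty$ & & $\ZM_2$ & $\ZM_2$ & $\infty$ & & & \\
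CII & & $2$ & & $\ZM_2$ & $\ZM_2$ & $8$ & & \\
C & & & $\infty$ & & $\ZM_2$ & $\ZM_2$ & $\infty$ & \\
CI & & & & $2$ & & $\ZM_2$ & $\ZM_2$ & $4$\\
\hline
\end{tabular}}
\end{center}
\end{theo}

Definition~\ref{def-equiv} covers gapped deformations. A {\it differentiable path of gapped systems} in the sense of \cite{BTW} consists of a $C^1$-path of rapidly decaying interactions $H_s$ and of states $\omega_s$ with
$$
\omega_s(A^*[H_s,A])\;\geq\; g\,\big(\omega_s(A^*A)-|\omega_s(A)|^2\big)
$$
for a fixed $g>0$. Moreover, $\partial_s\omega_s$ has to exist and be uniformly bounded with respect to one of the norms \eqref{eq-norm} below.

\begin{coro}
\label{coro-gapped}
If $\omega_J$ and $\omega_{J'}$ are joined by a differentiable path of gapped systems whose states are symmetric, then the conclusions of {\rm Theorem~\ref{theo-main}} hold. In particular, in all $16$ $\ZM_2$-cases the Pfaffian formula of {\rm \cite{DS}} gives the same sign at both ends of the path.
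\end{coro}

Part (i) and the entries $\infty$ are optimal, and the entries for $d=1$ are the known orders \cite{FK,MFM}. The other finite entries are only lower bounds. The predicted orders are larger, for example $16$ for DIII in $d=3$ and $\infty$ for class D, and these values are not proved here. For class D in $d=2$ the bound of \cite{Sop} is better than ours.

\subsection{The argument for class CII}

Suppose that the non-trivial insulator of class CII in $d=3$ could be deformed symmetrically into a product state. The deformation commutes with spin rotations, so it can be tensored with the quaternionic Hopf bundle over $S^4$. This contracts a certain family of time-reversal invariant states over $S^4$. The pump trades one parameter for one space dimension. After three steps there remains a loop of real rays in a Fock space. For the free family this loop is a M\"obius band, which is a contradiction.

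\vspace{.2cm}

In $d=11$ one would like to tensor, in addition, with the Bott bundle over $S^8$. This is impossible, because $N$ copies of an interacting deformation are only invariant under permutations and not under $O(N)$. It turns out that permutations suffice to produce the Bott class modulo $240$, and this is enough to detect a $\ZM_2$.

\subsection{Structure of the article}

Section~\ref{sec-LGA} collects the analytical tools and Section~\ref{sec-free} the $K$-theory of free families. Section~\ref{sec-pump} constructs the pump, and Section~\ref{sec-inv} uses it to define invariants of families over spheres. Section~\ref{sec-op} proves the periodicity statement. Theorem~\ref{theo-main} is proved in Section~\ref{sec-proof}, with the cases grouped by method.

\section{Locally generated automorphisms}
\label{sec-LGA}

The lattice is enlarged to $\Lambda=\ZM^d\times\ZM^\ell$ with points $z=(x,x')$. For $0\leq k\leq d$ set
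$$
\Gamma_k\,=\,\{(x,x')\in\RM^d\times\RM^\ell\,:\,x_{k+1}=\ldots=x_d=0\,,\;|x'|_1\leq|x|_1\}\;,
$$
and for $k\geq1$ set $Y_k^\pm=\{\pm x_k\geq0\}$. Then $\Gamma_0=\{0\}$ and
\begin{equation}
\label{eq-cones}
\dist(z,\Gamma_{k-1})\;\leq\;C\,\big(\dist(z,\Gamma_k)+|x_k|\big)\;.
\end{equation}
Fix an on-site insulator $J_0$, namely one acting on $V$ only. Its ground state is the product state $\omega_0$, with vacuum vector $\Omega$ in Fock space. On sites and modes that are added later, all states are extended by the vacuum.

\subsection{Review of the basic estimates}

Let $E_{z,R}$ be the trace-preserving conditional expectation onto the algebra of the cube of radius $R$ around $z$. An element $A$ is {\it almost local} if all the norms
\begin{equation}
\label{eq-norm}
\|A\|_{n,z}\;=\;\|A\|+\sup_{R\geq0}\,(1+R)^n\,\|A-E_{z,R}A\|
\end{equation}
are finite. For $Y\subset\RM^{d+\ell}$, let $\Dd(Y)$ be the Fr\'echet space of collections $\Psi=(\Psi_z)_{z\in\Lambda}$ of even skew-adjoint elements with
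$$
\sup_z\,(1+\dist(z,Y))^n\,\|\Psi_z\|_{n,z}\;<\;\infty\qquad\mbox{for all }n\;.
$$
Let $\Pp(Y)$ be the space of bounded maps $\Phi:[0,1]\to\Dd(Y)$ for which each $\Phi_z$ is norm-continuous, with the supremum seminorms. For $Y=\RM^{d+\ell}$ we write $\Dd$ and $\Pp$. The generators are the elements of $\Pp$. Automorphisms and derivations act on $\Dd$ term by term.

\vspace{.2cm}

Two estimates are taken from \cite[Section~2]{BTW}. For even $A$,
\begin{equation}
\label{eq-comm}
\|[A,A']\|_{n,z}\;\leq\;C_{n,n'}\,(1+|z-w|)^{-n'}\,\|A\|_{n+n',w}\,\|A'\|_{n+n',z}\;.
\end{equation}
Furthermore, $\alpha_s^\Phi$ exists for $\Phi\in\Pp$ and satisfies the Lieb-Robinson bound
\begin{equation}
\label{eq-LR}
\|(\alpha^\Phi_s)^{\pm1}A\|_{n,z}\;\leq\;C\,\|A\|_{n,z}\;,
\end{equation}
where $C$ depends only on $n$, on the lattice and on a bound for one seminorm of $\Phi$.

\begin{lemma}
\label{lem-calc}
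Let $\Phi,\Phi'\in\Pp$ and $\Psi\in\Dd$ depend smoothly on a parameter $b$.
\begin{enumerate}[{\rm (i)}]
\item If $\Psi$ is smooth in $\Dd(Y)$, then so is $(\alpha_s^\Phi)^{\pm1}\Psi$, uniformly in $s$.
\item If $\Phi-\Phi'$ is smooth in $\Pp(Y)$, then $(\alpha_s^\Phi-\alpha_s^{\Phi'})\Psi$ is smooth in $\Dd(Y)$, uniformly in $s$.
\item One has $\partial_b\alpha_1^\Phi=\delta_\Xi\circ\alpha_1^\Phi$ with $\Xi=\int_0^1\alpha_s^\Phi(\partial_b\Phi(s))\,ds$.
\item If $\Phi$ is smooth in $\Pp(\{0\})$, then $\alpha_1^\Phi$ is conjugation by an even unitary of $\Aa$ which is norm-continuous in $b$. This unitary is $T$-invariant if $\Phi$ is.
\end{enumerate}
\end{lemma}

\noindent {\bf Proof.} By \eqref{eq-comm} and $1+\dist(z,Y)\leq(1+|z-w|)(1+\dist(w,Y))$, the bilinear map $(\Psi',\Psi)\mapsto\delta_{\Psi'}\Psi$ is continuous from $\Dd(Y')\times\Dd(Y)$ to $\Dd(Y')\cap\Dd(Y)$. By \eqref{eq-LR}, the automorphisms preserve $\Dd(Y)$. Now Duhamel's formula
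$$
\alpha_s^\Phi-\alpha_s^{\Phi'}\;=\;\int_0^s\alpha_u^\Phi\,\delta_{\Phi(u)-\Phi'(u)}\,(\alpha_u^{\Phi'})^{-1}\alpha_s^{\Phi'}\,du
$$
gives (iii), and (i) follows by iterating it. Differentiating the same formula in $b$ gives (ii), because every resulting term contains $\Phi-\Phi'$ or one of its derivatives. In (iv) the sum $\sum_z\Phi_z(s)$ converges in norm, and the unitary is its time-ordered exponential.
\hfill $\Box$

\subsection{Localization of a generator}

The next lemma discards the part of $\Xi\in\Dd$ which does not move the vacuum. It is a version of the local Noether theorem of \cite{KS2}.

\begin{lemma}
\label{lem-Pi}
There is a linear map $\Pi:\Dd\to\Dd$, continuous on each $\Dd(Y)$, such that $\omega_0\circ\delta_{\Pi\Xi}=\omega_0\circ\delta_\Xi$, and such that $\Pi\Xi=0$ whenever $\omega_0\circ\delta_\Xi=0$.
\end{lemma}

\noindent {\bf Proof.} Let $p_z\in\Aa$ be the projection onto the vacuum at the site $z$. Choose a total order on $\Lambda$. In Fock space, the projections $e_z=(\one-p_z)\prod_{w<z}p_w$ are mutually orthogonal and sum to $\one-|\Omega\rangle\langle\Omega|$. Set
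$$
\psi_z\;=\;\sum_w e_z\,\Xi_w\Omega\;=\;e_z\,\delta_\Xi(p_z)\,\Omega\;.
$$
If $A$ is local with $\omega_0(A)=0$, then
\begin{equation}
\label{eq-tangent}
\omega_0(\delta_\Xi A)\;=\;-\sum_z\big(\langle\psi_z,A\Omega\rangle+\langle A^*\Omega,\psi_z\rangle\big)\;.
\end{equation}
Let $P_{z,R}$ be the product of the $p_w$ outside the cube of radius $R$ around $z$, and $P_{z,-1}=0$. These projections commute with $e_z$. The vector $\psi_{z,R}=(P_{z,R}-P_{z,R-1})\psi_z$ is even, is orthogonal to $\Omega$ and belongs to the Fock space of the cube. For $R\geq1$ its norm is at most $\|\delta_\Xi(p_z)-E_{z,R-1}\delta_\Xi(p_z)\|$. Let $a_{z,R}$ be the element of the algebra of the cube which acts as $|\psi_{z,R}\rangle\langle\Omega|$ on that Fock space, and put
$$
(\Pi\Xi)_z\;=\;\sum_{R\geq0}\,(a_{z,R}-a_{z,R}^*)\;.
$$
As $\|a_{z,R}\|=\|\psi_{z,R}\|$, continuity on $\Dd(Y)$ follows from \eqref{eq-comm}. Since $(\Pi\Xi)_z\Omega=\psi_z$, the vectors $\psi_z$ are the same for $\Xi$ and $\Pi\Xi$, and \eqref{eq-tangent} gives the first identity. Finally, \eqref{eq-tangent} with $A=a_{z,R}$ reads $\omega_0(\delta_\Xi A)=-\|\psi_{z,R}\|^2$, which gives the last claim.
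\hfill $\Box$

\section{Review of free families}
\label{sec-free}

A {\it parameter space} $B$ is a finite pointed CW complex with a cellular involution $\tau$ fixing the base point. It is embedded equivariantly in a Euclidean space, and smooth objects over $B$ are germs on neighborhoods of $B$. The involution is trivial unless stated otherwise, and it never acts on the suspension coordinate of $\Sigma B$. The symbol $S^{p+q\sigma}$ denotes the one-point compactification of $\RM^p\times\RM^q$, with $\tau=-\one$ on $\RM^q$. Finally, $B_+$ is $B$ with a disjoint base point.

\vspace{.2cm}

Let $\Bb(Y)$ be the algebra of real matrices on $\Lambda$ with $|a_{zw}|\leq C_n(1+|z-w|+\dist(z,Y))^{-n}$ for all $n$. Its norm closure is an ideal of the uniform Roe algebra, and $\Bb(Y)$ is stable under holomorphic functional calculus by \cite{Jaf}. A {\it free family of dimension $k$} over $B$ is a smooth family of insulators $J_b$ on $\Lambda$, with the anticommutation with $t$ replaced by $J_{\tau b}=-tJ_bt^{-1}$, such that
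$$
J_b-J_0\;\in\;\Bb(\Gamma_k)\otimes{\rm End}(V)\;,\qquad J_b=J_0\;\mbox{ near the base point}\;.
$$
Let $F_k^j(B)$ be the set of homotopy classes, in the limit of large $\ell$ and large on-site data $(V,J_0,t)$. The index $j$ may also be A or AIII. This is a van Daele $K$-group \cite{Dae,Kel,Kub1}. It is the degree zero part of a cohomology theory in $B$, which has long exact sequences for ideals. For $k=0$ the algebra is that of the compact operators, and the theory is topological $K$-theory.

\vspace{.2cm}

If a vector bundle $E\subset B\times\KM^N$ has the projections $e_b$, its product with an insulator $J$ is
\begin{equation}
\label{eq-product}
e_b\otimes J+(\one-e_b)\otimes J_0\qquad\mbox{on the fiber }\KM^N\otimes_\KM V\;.
\end{equation}
For $\KM=\HM$ the product has no quaternionic symmetry left and belongs to the class $j-4$. In the classes AI and AII one takes Real bundles, $e_{\tau b}=\overline{e_b}$, and lets $t$ act on $\CM^N$ by conjugation.

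\begin{proposi}
\label{prop-MV}
The Mayer-Vietoris maps $\partial:F^j_k(\Sigma B)\to F^j_{k-1}(B)$ for the cut $x_k=0$ are isomorphisms, and the same holds in all degrees of the theory. Consequently
$$
F_d^j(B)\cong\widetilde{KO}{}^{d-j}(B)\;,\qquad F_d^{\rm A}(B)\cong\widetilde K^{d}(B)\;,\qquad F_d^{\rm AIII}(B)\cong\widetilde K^{d-1}(B)\;.
$$
For $j\in\{0,4\}$ and any involution, $F_d^j(B)\cong\widetilde{KR}{}^{d-j}(B)$. These isomorphisms respect products with vector bundles and the maps which forget symmetries.
\end{proposi}

\noindent {\bf Proof.} This is the argument of \cite{HRY}. Set $\Gamma^\pm_k=\Gamma_k\cap Y^\pm_k$. The two corresponding ideals have the ideal of $\Gamma_k$ as their sum and, by \eqref{eq-cones}, the ideal of $\Gamma_{k-1}$ as their intersection. It remains to show that their $K$-theory vanishes in the limit $\ell\to\infty$. Let $\iota$ be the inclusion given by $\ZM^\ell\subset\ZM^{\ell+1}$. Let $U$ be the translation by one step in both $x_k$ and the new coordinate. It maps $\Gamma_k^+$ into itself. Hence $\varrho(a)=\sum_{n\geq0}U^n\iota(a)U^{-n}$ is a $*$-homomorphism into the ideal of $\Gamma_k^+$. It is the orthogonal sum of $\iota$ and $U\varrho\, U^{-1}$, so $\varrho_*=\iota_*+\varrho_*$ and $\iota_*=0$. For $\Gamma_k^-$ one reverses the step in $x_k$. The compatibilities hold because Mayer-Vietoris maps are natural.
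\hfill $\Box$

\vspace{.2cm}

The pairing with the Dirac operator built from $x_1,\ldots,x_d$ is defined on $F^j_d(S^0)$, because $|x|$ is a proper function on $\Gamma_d$. It is additive and takes a generator as its value on the standard lattice Dirac models \cite{GS,Kub1}. It is therefore an isomorphism, and the class of $J$ in $F_d^j(S^0)$ will be identified with $\Ind(J)$.

\vspace{.2cm}

The following facts from topological $K$-theory will be used \cite{Ati}.
\begin{enumerate}[(K1)]
\item The reduced Hopf bundle over $\CM P^1=S^2$ induces complex periodicity. Over $\CM P^1=S^{1+\sigma}$ it induces Real periodicity, so that $\widetilde{KR}{}^n(S^{p+q\sigma})=KO^{n-p+q}({\rm pt})$. The reduced Hopf bundle over $\HM P^1$ induces $F^j_d(S^0)\cong F_d^{j-4}(S^4)$ for $j=5,6,7$.
\item The reduced M\"obius bundle over $S^1$ acts as $\eta\in KO_1$, and $\eta^2$ generates $KO_2$.
\item There are generators $\theta_r$ of $KO_{4r}$, $r\in\ZM$, with $\theta_r\theta_{r'}=4\,\theta_{r+r'}$ if $r$ and $r'$ are odd, and $\theta_r\theta_{r'}=\theta_{r+r'}$ otherwise. Multiplication by $\theta_{2r}$ is an isomorphism.
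\item Passing from AI, AII or C to A, and from CII or CI to AIII, is complexification. It maps $\theta_r$ to a generator for even $r$ and to twice a generator for odd $r$. (For CI, one replaces $t$ by its product with the complex unit.) Passing from AIII to BDI is realification, which is multiplication by $2$ in degree $0$.
\end{enumerate}

\section{Interacting families and the pump}
\label{sec-pump}

\subsection{Interacting families}

From here on, the only symmetry imposed on a family of states is time reversal, if the class has one. Note that $T$ is an involution on even states and on $\Dd$.

\begin{defini}
\label{def-family}
A family of dimension $k$ over $B$ consists of even pure states $\omega_b$ with $\omega_{\tau b}=T\omega_b$ and $\omega_b=\omega_0$ near the base point, for which there is a smooth $1$-form $G$ with values in $\Dd(\Gamma_k)$ such that
\begin{equation}
\label{eq-conn}
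d\,\omega_b(A)\;=\;\omega_b(\delta_{G}A)\qquad\mbox{for all almost local }A\;.
\end{equation}
Such a form $G$ is called a connection. A homotopy is a family over $B\times[0,1]$ which equals $\omega_0$ near $\{*\}\times[0,1]$. The set of classes modulo homotopy, enlargement of $\ell$ and of $(V,J_0,t)$, and isomorphism of the latter data is denoted by $X^j_k(B)$.
\end{defini}

Condition \eqref{eq-conn} is affine in $G$. Hence local connections can be patched by a partition of unity. By averaging and by a cut-off, $G$ can be chosen equivariant and equal to zero near any closed invariant set around which $\omega_b=\omega_0$. Such choices are always made below. Along a smooth path $c$, differentiating $\omega_{c(s)}\big((\alpha_s^{c^*G})^{-1}A\big)$ shows
\begin{equation}
\label{eq-transport}
\omega_{c(s)}\;=\;\omega_{c(0)}\circ\alpha_s^{c^*G}\;.
\end{equation}
A {\it lift} is a smooth map $b\mapsto\Phi(b)\in\Pp(\Gamma_k)$ with $\omega_b=\omega_0\circ\alpha_1^{\Phi(b)}$. By \eqref{eq-transport}, a family over a connected space has local lifts. Conversely, states with local lifts have a connection, given locally by $(\alpha_1^\Phi)^{-1}\Xi$ with $\Xi$ as in Lemma~\ref{lem-calc}(iii).

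\begin{lemma}
\label{lem-functor}
$X_k^j$ is a contravariant homotopy functor with values in commutative monoids, the sum being the stacking of states. It has the following properties.
\begin{enumerate}[{\rm (i)}]
\item A class vanishes if and only if it has a representative with a global equivariant lift that is zero near the base point.
\item If $f:B'\to B$ and $f^*y=0$, then $y$ is pulled back from the mapping cone of $f$.
\item $X_k^j(\Sigma B)$ is a group, and its sum agrees with the one defined by the pinch map.
\item If a class over $B_1\wedge\ldots\wedge B_n$ vanishes over $(B_1\times\ldots\times B_n)_+$, then it vanishes.
\end{enumerate}
\end{lemma}

\noindent {\bf Proof.} To pull back along a continuous equivariant map, extend it to the ambient spaces and approximate it uniformly by a smooth equivariant map. Two close approximations are joined by a straight line, and homotopies are approximated in the same way.

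(i) Transport along a null-homotopy gives such a lift. Conversely, $u\mapsto\omega_0\circ\alpha_1^{u\Phi(b)}$ is a null-homotopy.

(ii) Passing to the mapping cylinder, let $B'\subset B$. Run the null-homotopy of the restriction up to the time $\chi(b)$, where $\chi$ is an invariant cut-off equal to $1$ near $B'$. The new family equals $\omega_0$ near $B'$. It descends to $B/B'$, which can be embedded by $b\mapsto(\rho(b),\rho(b)b)$ with a smooth invariant $\rho\geq0$ vanishing exactly on $B'$.

(iii) Let $\omega$ be a family over $\Sigma B\vee\Sigma B$ and add a second copy of $V$ in the vacuum. Over the second wedge summand, rotate the two copies into each other. The rotation fixes the vacuum, commutes with $T$ and carries local lifts to local lifts, so it defines a homotopy. Hence $\omega$ is equivalent to the stack of its two restrictions, each extended by $\omega_0$. Pulling back by the pinch map proves the claim. Inverses are obtained by reversing the suspension coordinate.

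(iv) Let $Q$ be the product and $W\subset Q$ the subspace collapsed in the smash product. By (ii), the class is pulled back along the connecting map $Q/W\to\Sigma(W_+)$. The composite of this map with $\Sigma(W_+)\to\Sigma(Q_+)$ is null-homotopic. The latter inclusion has a left homotopy inverse, by the standard splitting of a suspended product, which is natural and thus equivariant. So the connecting map is null-homotopic.
\hfill $\Box$

\vspace{.2cm}

A free family defines a family $\omega_{J_b}$. Indeed, Kato's generator $\kappa=-\frac12(dJ)J$ is skew-adjoint and satisfies $dJ=[\kappa,J]$. With an orthonormal basis $(f_{z,a})_a$ at the site $z$, set
\begin{equation}
\label{eq-Kato}
G_z\;=\;\tfrac14\sum_a\gamma(f_{z,a})\,\gamma(\kappa f_{z,a})\;.
\end{equation}
Then $\delta_G\gamma(f)=-\gamma(\kappa f)$, so $G$ is a connection. One obtains a natural homomorphism $F_k^j(B)\to X_k^j(B)$. The elements of its kernel will be called {\it null}. They form a subgroup.

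\subsection{The pump}

Let $\omega_{s,b}$ be a family of dimension $k\geq1$ over $\Sigma B$, written on $[0,1]\times B$. Let $\Phi(b)\in\Pp(\Gamma_k)$ be the $s$-component of a connection, and let $\Phi^+(b)$ consist of its terms with $x_k\geq0$. Set
$$
\varphi_b\;=\;\omega_0\circ\alpha_1^{\Phi^+(b)}\;.
$$

\begin{proposi}
\label{prop-pump}
The states $\varphi_b$ form a family of dimension $k-1$. This defines a natural homomorphism $X_k^j(\Sigma B)\to X_{k-1}^j(B)$ which commutes with forgetting $T$. On free families it agrees with the isomorphism $\partial$ of {\rm Proposition~\ref{prop-MV}}, up to the choice of orientation.
\end{proposi}

\noindent {\bf Proof.} The states are even, pure and equivariant, and they equal $\omega_0$ near the base point. Only the support of the connection needs an argument. Let $\Xi$ and $\Xi^+$ be the $1$-forms which Lemma~\ref{lem-calc}(iii) associates to $\Phi$ and $\Phi^+$. Then $\Xi^+$ is smooth in $\Dd(\Gamma_k)\cap\Dd(Y_k^+)$. Because $\Phi-\Phi^+$ is smooth in $\Pp(Y_k^-)$, Lemma~\ref{lem-calc} shows that
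$$
\Xi-\Xi^+\;=\;\int_0^1\alpha_s^\Phi\big(d\Phi(s)-d\Phi^+(s)\big)\,ds\;+\;\int_0^1\big(\alpha_s^\Phi-\alpha_s^{\Phi^+}\big)\big(d\Phi^+(s)\big)\,ds
$$
is smooth in $\Dd(Y_k^-)$. By \eqref{eq-transport}, $\omega_0\circ\alpha_1^{\Phi(b)}=\omega_{1,b}=\omega_0$ for all $b$. Therefore $\omega_0\circ\delta_\Xi=0$ and $\Pi\Xi=0$. It follows that
$$
\Pi\Xi^+\;=\;\Pi(\Xi^+-\Xi)\;\in\;\Dd(\Gamma_k)\cap\Dd(Y_k^+)\cap\Dd(Y_k^-)\;=\;\Dd(\Gamma_{k-1})\;,
$$
where the last equality is due to \eqref{eq-cones}. Since $d\varphi_b=\omega_0\circ\delta_{\Pi\Xi^+}\circ\alpha_1^{\Phi^+}$, the form $(\alpha_1^{\Phi^+})^{-1}\Pi\Xi^+$ is a connection with values in $\Dd(\Gamma_{k-1})$.

The same construction over $B\times[0,1]$ shows that the class of $\varphi$ depends neither on the connection nor on the representative. Additivity follows by using the sum of two connections for a stack, and naturality by pulling back connections.

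For a free family use \eqref{eq-Kato}. Truncation replaces $\kappa$ by $\frac12(\chi\kappa+\kappa\chi)$, where $\chi$ is the indicator function of $Y_k^+$. Evolving $J_0$ with this generator gives a path over $\Bb(\Gamma_k^+)$ which agrees with the given loop modulo $\Bb(\Gamma_k^-)$. The endpoint of such a lifted path represents the connecting map $\partial$, and its ground state is $\varphi_b$.
\hfill $\Box$

\section{Invariants of families over spheres}
\label{sec-inv}

Let $B$ be connected. By Lemma~\ref{lem-calc}(iv), a family of dimension $0$ over $B$ is a continuous family of rays in the even Fock space, hence a line bundle. Pumping $d$ times thus associates to each $y\in X_d^j(\Sigma^dB)$ a line bundle $\Ll(y)$ over $B$. It is natural in $B$ and multiplicative under stacking. If the class has a time reversal, then $T$ is implemented on Fock space by an antiunitary which fixes $\Omega$ and squares to $\one$ on even vectors. In this case $\Ll(y)$ is a Real line bundle.

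\begin{proposi}
\label{prop-inv}
There are homomorphisms
\begin{align*}
\deg&:X_d^2(S^{d+2})\to\ZM\;, & w&:X_d^j(S^{d+1})\to\ZM_2\;\;\;(j=1,3)\;, & \epsilon&:X_d^2(S^d)\to\ZM_2\;,\\
\mu&:X_d^1(S^{d-1})\to\ZM_8\;, & \mu'&:X_d^3(S^{d-1})\to\ZM_2\;, &&
\end{align*}
where for $d=1$ the last two are defined on the invertible elements. Each of them maps a generator of the corresponding cyclic group $F_d^j$ to a generator. Moreover, $\deg$ is $\pm1$ on a generator of $F_d^{\rm A}(S^{d+2})$ for even $d$.
\end{proposi}

\noindent {\bf Proof.} By Propositions~\ref{prop-MV} and \ref{prop-pump}, it suffices to define these maps after pumping, and to exhibit in each case one free example on which the value is a generator. Pumped classes are invertible by Lemma~\ref{lem-functor}(iii).

\vspace{.1cm}

{\it The maps $\deg$ and $w$.} Let $\deg(y)$ be the Chern number of $\Ll(y)$ over $S^2$. Let $w(y)$ be the Stiefel-Whitney number of the real part of $\Ll(y)$ over $S^1$. For two fermion modes, all rays in the span of $\Omega$ and $c_1^*c_2^*\Omega$ are quasi-free. They form a sphere with Chern number $\pm1$. Both vectors are $T$-invariant if $T$ fixes $c_1$ and $c_2$, and also if $Tc_1=c_2$ and $Tc_2=-c_1$. The real rays then form a M\"obius band, for $j=1$ and $j=3$ respectively. In class A, occupy one mode in the Hopf line bundle. After stacking with one fixed occupied mode, the Fock line is again the Hopf bundle.

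\vspace{.1cm}

{\it The map $\epsilon$.} Let $\varphi$ be an invertible element of $X_0^2(S^0)$. For a suitable $\varphi'$, the stack $\varphi\otimes\varphi'$ is a vector state in Fock space. Its restriction $\varphi$ is then normal in the Fock representation. Being pure and even, it is given by a vector of definite parity. This parity is additive and is not changed by even unitaries. It is odd for one occupied mode.

\vspace{.1cm}

{\it The maps $\mu$ and $\mu'$.} Let $\varphi$ represent an invertible element of $X_1^j(S^0)$. Let $\Mm(\varphi)$ be the von Neumann algebra generated by the sites with $x_1\geq0$ in the GNS representation of $\varphi$. It carries the grading and the action of $T$, and stacking gives the graded tensor product.

First let us show that homotopies do not change $\Mm(\varphi)$. Let $\Phi\in\Pp(\Gamma_1)$ be $T$-invariant. Define $\Phi'$ by applying to each $\Phi_z$ the trace-preserving conditional expectation onto the half-space, $x_1\geq0$ or $x_1<0$, that contains $z$. Then $\Phi-\Phi'\in\Pp(\{0\})$ by \eqref{eq-cones}. Hence $\alpha_1^\Phi(\alpha_1^{\Phi'})^{-1}$, which is generated by $\alpha_s^{\Phi'}(\Phi(s)-\Phi'(s))$, is inner. As $\alpha_1^{\Phi'}$ preserves the half-space algebra and commutes with the grading and with $T$, one obtains an equivariant isomorphism $\Mm(\varphi\circ\alpha_1^\Phi)\cong\Mm(\varphi)$.

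For an inverse $\varphi'$, the graded tensor product of $\Mm(\varphi)$ and $\Mm(\varphi')$ is thus a factor of type I. The state $\varphi'$ defines a normal conditional expectation from it onto $\Mm=\Mm(\varphi)$. So $\Mm$ is of type I by \cite{Tom}. The even part of its center is central in the product and therefore trivial. Consequently $\Mm$ is a factor of type I or a sum of two such factors exchanged by the grading.

Let $j=1$, so that $T^2={\rm id}$. There is an even $T$-invariant projection $e\neq0$ with $\dim e\Mm e<\infty$, for example the supremum of the images of a minimal projection under $T$ and the grading. The $T$-fixed part of $e\Mm e$ is a central simple graded real algebra. Let $\mu(\varphi)$ be its class in the graded Brauer group of $\RM$, which is $\ZM_8$ \cite{Wal}. It does not depend on $e$, since two choices are corners of a common one. It is additive and vanishes on $\omega_0$. The Kitaev chain has one unpaired Majorana operator at the cut, which gives a Clifford algebra on one generator. This class generates $\ZM_8$.

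Let $j=3$, so that $T^2$ is the grading. An odd self-adjoint central unitary would be unique up to a sign and therefore fixed by $T^2$, which is absurd. So $\Mm$ is a factor. Its grading is implemented by a self-adjoint unitary $u\in\Mm$, unique up to a sign. Define $\mu'$ by $Tu=(-1)^{\mu'}u$. This is additive and vanishes on $\omega_0$. Two Kitaev chains exchanged by $T$ have unpaired operators with $T\gamma_1=\gamma_2$ and $T\gamma_2=-\gamma_1$. Then $T(\imath\gamma_1\gamma_2)=-\imath\gamma_1\gamma_2$, and so $\mu'=1$.
\hfill $\Box$

\section{Operations on null classes}
\label{sec-op}

\subsection{Gauge bundles and coverings}

\begin{lemma}
\label{lem-twist}
Let $y\in F_d^j(B')$ be represented by a family with a global equivariant lift $\Phi(b')$ whose terms are invariant under the unit scalars. Let $E$ be a line bund1e over $\KM$ on $B$, Real in the classes {\rm AI} and {\rm AII}. For $\KM=\RM$, it may also be the bundle spanned by the sheets of a finite covering. Then $E\times y$ is null over $(B\times B')_+$.
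\end{lemma}

\noindent {\bf Proof.} Embed $E$, of rank $n$, smoothly and isometrically in $B\times\KM^N$. Choose locally a smooth unitary frame $u_b$ of $\KM^N$ whose first $n$ vectors span $E_b$. For a covering, let these vectors be the sheets. The frame acts on $\KM^N\otimes_\KM V$ and thereby as an on-site automorphism fixing $\omega_0$. Let $\Phi^{(i)}$ be the generator $\Phi(b')$ acting on the $i$th copy of $V$, and set
$$
\Phi^E(b,b')\;=\;u_b\big(\Phi^{(1)}+\ldots+\Phi^{(n)}\big)\;.
$$
A change of frame multiplies the first vector by a unit scalar or permutes the first $n$ vectors, and it mixes the remaining ones. None of this changes $\Phi^E$. So $\Phi^E$ is globally defined. It is smooth in $\Pp(\Gamma_d)$ by \eqref{eq-comm}. It is equivariant, because for a Real bundle $\overline{u_b}$ is a frame at $\tau b$. It evolves $\omega_0$ into the ground state of \eqref{eq-product}, so Lemma~\ref{lem-functor}(i) applies.
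\hfill $\Box$

\begin{coro}
\label{coro-twist}
Let $y\in F_d^j(S^0)$ have a symmetric lift. Then its product with any external product of reduced Hopf and M\"obius bundles is null over the corresponding sphere. Here complex Hopf bundles are admitted for $\KM=\CM$, over $S^{1+\sigma}$ in the classes {\rm AI} and {\rm AII} and over $S^2$ otherwise. One quaternionic Hopf bundle is admitted for $\KM=\HM$.
\end{coro}

\noindent {\bf Proof.} Over the product of the spheres, such a class is an integer combination of line bundles over $\KM$. Apply Lemma~\ref{lem-twist} and then Lemma~\ref{lem-functor}(iv).
\hfill $\Box$

\subsection{Bott periodicity modulo $m_r$}

Let $M^n=S^{n-1}\cup_{m_r}e^n$ be the Moore space and $q:M^n\to S^n$ the collapse map. Two classical results are needed.
\begin{enumerate}[(H1)]
\item For $r\geq1$, the stable stem $\pi^s_{4r-1}$ has an element of order $m_r$ whose real $e$-invariant has order $m_r$ \cite{Ada,Qui}. It extends to a stable map $M^{4r}\to S^0$, whose degree in $\widetilde{KO}(M^{4r})=\ZM/m_r$ is $\pm m_r$ times the $e$-invariant \cite[\S12]{Ada}. A suitable multiple $\xi$ of this map therefore satisfies $\xi^*1=q^*\theta_r$.
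\item The identity component of $\Omega^\infty\Sigma^\infty S^0$ is the plus construction $(B\mathfrak{S}_\infty)^+$ of the classifying space of the infinite symmetric group. Its map to $BO$, induced by the unit of $KO$-theory, restricts on $B\mathfrak{S}_n$ to the reduced permutation bundle \cite{BP,Seg}.
\end{enumerate}

\begin{proposi}
\label{prop-period}
Let $j\in\{1,2,3\}$, $a\geq0$ and $r\geq1$. If $y\in F_d^j(S^a)$ is null, then the image of $\theta_r\,y\in F_d^j(S^{a+4r})$ in the group $X_d^j(S^{a+4r})$ is divisible by $m_r$.
\end{proposi}

\noindent {\bf Proof.} The alternating group $\mathfrak{A}_\infty$ is simple. So $(B\mathfrak{S}_\infty)^+$ is obtained from $B\mathfrak{S}_\infty$ by attaching one $2$-cell and one $3$-cell, and the quotient by $B\mathfrak{S}_\infty$ is acyclic and simply connected, hence contractible. By (H2) and compactness, $\xi$ is represented by a map
$$
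\xi\,:\,M^{4r}\;\to\;\widehat W\;=\;W\cup e^2\cup e^3\;,
$$
where $W$ is a finite subcomplex of some $B\mathfrak{S}_n$ and $\widehat W/W$ is contractible. There is a class $u\in\widetilde{KO}(\widehat W)$ with $\xi^*u=q^*\theta_r$ and $u|_W=[E]-n$, where $E$ comes from an $n$-fold covering.

By Lemma~\ref{lem-functor}(i), $y$ has a global equivariant lift. The unit scalars $\pm1$ fix all even elements. Hence Lemma~\ref{lem-twist} shows that $u\times y$ is null over $(W\times S^a)_+$. By Lemma~\ref{lem-functor}(ii), its image in $X_d^j((\widehat W\times S^a)_+)$ is pulled back from
$$
(\widehat W\times S^a)/(W\times S^a)\;=\;(\widehat W/W)\wedge (S^a)_+\;.
$$
This space is contractible, so $u\times y$ is null. Pulling back by $\xi$ and using Lemma~\ref{lem-functor}(iv), one finds that $q^*(\theta_ry)$ is null over $M^{4r}\wedge S^a=M^{a+4r}$.

The mapping cone of $q$ is a sphere $S^{a+4r}$, into which the target of $q$ is mapped with degree $\pm m_r$. The claim now follows from Lemma~\ref{lem-functor}(ii) and (iii).
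\hfill $\Box$

\vspace{.2cm}

For $r=0$ the class $\theta_0y=y$ is itself null. In all applications below, a homomorphism of Proposition~\ref{prop-inv} takes on $\theta_ry$ a value which is zero for $r=0$ and divisible by $m_r$, hence by $8$, for $r\geq1$.

\section{Proof of the stability theorem}
\label{sec-proof}

Let $J$ and $J'$ be equivalent under interactions. As the index is additive, $J''$ can be absorbed into both. Equip $V\oplus V$ with $t\oplus(-t)$ and with the on-site insulator
$$
J_0\;=\;\begin{pmatrix}0&\one\\-\one&0\end{pmatrix}\;.
$$
It anticommutes with $J\oplus(-J)$. Hence $\cos(s)J_0+\sin(s)(J\oplus(-J))$ is a path of insulators from $J_0$ to $J\oplus(-J)$, and its generator \eqref{eq-Kato} is symmetric. Concatenating this generator with the one of Definition~\ref{def-equiv}, after a change of time, shows that $J'\oplus(-J)$ has a symmetric lift. Its class is
$$
\nu\;=\;\Ind(J')-\Ind(J)\;\in\;F_d^j(S^0)\;.
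$$
It remains to determine which $\nu$ can have a symmetric lift.

\subsection{The $\ZM_2$-entries for $j\in\{1,2,3,5,6,7\}$}
\label{sec-Z2a}

Suppose that $\nu\neq0$. If $j\geq5$, multiply $\nu$ by the reduced quaternionic Hopf bundle. If $j-d\equiv1$, multiply it by $\eta$. By Corollary~\ref{coro-twist}, (K1) and (K2), the result is a null generator
$$
y\;\in\;F_d^{j'}(S^a)\;=\;\ZM_2\;,\qquad j'\in\{1,2,3\}\;,\quad 0\leq a\leq 6\;,\quad j'-d+a\equiv2\;\;{\rm mod}\;8\;.
$$
(The value $a=6$ does not occur here, but is admitted for use in Section~\ref{sec-Z}.) Thus $d-a-(j'-2)=8r$ for some integer $r$. The left side is at least $-6$, so $r\geq0$. By (K3), $\theta_{2r}y$ generates $F_d^{j'}(S^{d+2-j'})$. Proposition~\ref{prop-inv} provides a homomorphism to $\ZM_2$ which does not vanish on it, namely $w$ for $j'=1$, $\epsilon$ for $j'=2$ and $\mu'$ for $j'=3$. This contradicts Proposition~\ref{prop-period}.

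\subsection{The $\ZM_2$-entries for $j\in\{0,4\}$}

Suppose again that $\nu\neq0$. Choose $a\in\{0,1\}$ with $j-d+a\equiv2$ modulo $8$. Then $d=2n+a$ with $n$ odd. Set
$$
Z\;=\;S^{a+n+n\sigma}\;,\qquad Z'\;=\;Z\wedge S^{2\sigma}\;.
$$
By (K1), $F_d^j(Z)=KO_2$, and this group is generated by the product of $\eta^a\nu$ with $n$ Real Hopf classes. By Corollary~\ref{coro-twist}, all of $F_d^j(Z)$ is therefore null. On the other hand, $F_d^j(Z')\cong KO_0$. Without its involution $Z'$ is $S^{d+2}$, and a generator $y$ of $F_d^j(Z')$ becomes a generator of $F^{\rm A}_d(S^{d+2})$ when $T$ is forgotten. Thus
\begin{equation}
\label{eq-odd}
\deg(y)\;=\;\pm1\;.
\end{equation}
Since $y$ is null on $Z\subset Z'$, Lemma~\ref{lem-functor}(ii) shows that its image is $p^*v$, with the quotient map $p:Z'\to Z'/Z$ and some $v\in X_d^j(Z'/Z)$.

\vspace{.2cm}

Let $C\subset\CM$ be the unit circle with the antipodal involution. Then
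$$
Z'/Z\;=\;S^{a+n+1+n\sigma}\wedge C_+\;.
$$
The map $(\zeta,c)\mapsto(\zeta\overline c,c)$ on $\CM\times C$ turns two sign coordinates into two trivial ones. Applying it $(n-1)/2$ times gives an equivariant homeomorphism
$$
Z'/Z\;\cong\;\Sigma^dB\;,\qquad B\;=\;S^\sigma\wedge C_+\;.
$$
The space $B$ is connected, so the pump yields a Real line bundle $\Ll(v)$ over $B$. Its pull-back to the torus $S^\sigma\times C$ has an even Chern number. Indeed, cut the torus along $S^\sigma\times\{\pm1\}$. Choose a unit section on one of these circles and use its image under $T$ on the other. The involution exchanges the two cylinders, reverses the orientation and conjugates the bundle. Hence the two relative Chern numbers are equal.

\vspace{.2cm}

Now forget $T$. Then $B\simeq S^2\vee S^1$, and the sphere $i:S^2\to B$ is homologous to the image of the torus. So $\deg((\Sigma^di)^*v)$ is even. As $d\geq2$, the group $\pi_{d+2}(\Sigma^dB)=\ZM\oplus\ZM_2$ is generated by $\Sigma^di$ and a torsion element. The map $g\mapsto\deg(g^*v)$ is a homomorphism from this group to $\ZM$ by Lemma~\ref{lem-functor}(iii). It thus takes only even values. For $g=p$ this contradicts \eqref{eq-odd}, and the proof of Theorem~\ref{theo-main}(i) is complete.

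\subsection{The integer entries}
\label{sec-Z}

Here $\nu$ is viewed as an integer, and signs are ignored.

\vspace{.2cm}

\noindent {\it Classes {\rm A, AI, AII} and {\rm C}.} In class A, the product of $\nu$ with $\frac d2+1$ complex Hopf classes is null over $S^{d+2}$ and has degree $\nu$. So $\nu=0$. For the other three classes, a symmetric lift is also symmetric in class A, and complexification is injective by (K4).

\vspace{.2cm}

\noindent {\it Class {\rm D}.} Let $d=4r-2$. By (K3), $\theta_r\nu$ is $\nu$ times a generator of $F_d^2(S^{d+2})$. Its degree $\nu$ is divisible by $m_r$ by Proposition~\ref{prop-period}.

\vspace{.2cm}

\noindent {\it Class {\rm BDI}.} Let $d=4r+1$. The class $\theta_r\nu\in F_d^1(S^{d-1})=\ZM$ equals $\nu$ for even $r$ and $4\nu$ for odd $r$. By Proposition~\ref{prop-period}, $\mu$ vanishes on it. Hence $8$ divides $\nu$ for $d\equiv1$, and $2$ divides $\nu$ for $d\equiv5$.

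\vspace{.2cm}

\noindent {\it Class {\rm DIII}.} Let $d\equiv3$. If $\nu$ were odd, $\eta^2\nu$ would be a null generator of $F_d^3(S^2)=\ZM_2$, which is excluded by Section~\ref{sec-Z2a}. Let $d=8r-1$. Then $\theta_{2r}\nu$ is $\nu$ times a generator of $F_d^3(S^{d+1})$. As $w$ vanishes on it, $\nu$ is even.

\vspace{.2cm}

\noindent {\it Class {\rm AIII}.} The product of $\nu$ with $\frac{d-1}2$ complex Hopf classes is null over $S^{d-1}$. By (K4), its image in $F_d^1(S^{d-1})=\ZM$ is $2\nu$. Applying $\mu$ shows that $4$ divides $\nu$.

\vspace{.2cm}

\noindent {\it Classes {\rm CII} and {\rm CI}.} A symmetric lift is also symmetric in class AIII. By (K4), the index in that class is $\nu$ if $j-d\equiv0$, and $2\nu$ if $j-d\equiv4$. This gives the entries of CI, and that of CII for $d\equiv1$. For CII and $d=8r+5$, the quaternionic Hopf bundle turns $\nu$ into a null class $y\in F_d^1(S^4)$. Then $\theta_{2r}y\in F_d^1(S^{d-1})=\ZM$ equals $\nu$, and applying $\mu$ shows that $8$ divides $\nu$. This completes the proof of Theorem~\ref{theo-main}.
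\hfill $\Box$

\subsection{Gapped paths}

\noindent {\bf Proof of Corollary~\ref{coro-gapped}.} By \cite[Theorem~3.2]{BTW}, the states of the path satisfy $\partial_s\omega_s=\omega_s\circ\delta_{\Phi(s)}$ for some generator $\Phi$. Because each $\omega_s$ is symmetric, this equation remains valid when $\Phi$ is averaged over the compact group generated by the unit scalars and $T$. The averaged generator is symmetric, and it carries $\omega_J$ to $\omega_{J'}$ by the argument for \eqref{eq-transport}. So Theorem~\ref{theo-main} applies. The last claim follows because the Pfaffian formula computes the $\ZM_2$-index \cite{DS}.
\hfill $\Box$

\end{document}
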